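\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend,ruled]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question}{Main Question}

\DeclareMathOperator{\QIC}{QIC}
\DeclareMathOperator{\QICZ}{QICZ}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\AND}{\textsc{And}}
\newcommand{\Echo}{\textsc{Echo}}

\title{Every Two-Party Function Can Be Computed\\ with Vanishing Quantum Information Leakage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

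\begin{abstract}
We show that two honest-but-curious quantum parties can evaluate any function
of their classical inputs while revealing almost nothing beyond its value.
For every $G$ and every $\epsilon>0$, we give a zero-error protocol for $G$
whose quantum information cost, summed over all rounds, is at most $\epsilon$
on every distribution over $0$-inputs \emph{and} on every distribution over
$1$-inputs. This disproves a conjecture of Anshu, Ben-David, and Kundu.
With $r$ messages the cost is $O_G(\log r/r)$. By a known lower bound, this is
optimal up to polylogarithmic factors in $r$ for every total Boolean function
that is not an XOR of two local bits.

We also give two more efficient versions. The first reduces the dependence on
$G$ to essentially $\gamma_2(G)^2$, which gives polynomial communication for
equality and for the millionaires' problem. The second assumes that the
parties have classical private coins. It evaluates any circuit with polynomial
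communication, for any number of parties and against every coalition.
\end{abstract}

\section{Introduction}

When two parties compute a function of their private inputs, they learn its
value. Must they learn anything else? With classical communication and no
computational assumptions, the answer is almost always yes. It remains yes
if the parties follow the protocol faithfully, and if they may talk for as long
as they like.

For quantum protocols, the standard measure of what the parties learn is
Touchette's quantum information cost $\QIC(\Pi,\mu)$ of a protocol $\Pi$ on an
input distribution $\mu$ \cite{Tou15}. To avoid charging for the output, one
can restrict to distributions on which the output is fixed. This leads to the
following measure, due to Anshu, Ben-David, and Kundu \cite{ABK21}:
\[
\QICZ(G)=\inf_{\Pi}\ \sup_{\mu}\ \QIC(\Pi,\mu).
\]
Here $\Pi$ ranges over protocols that compute the Boolean function $G$ with
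bounded error on every input, and $\mu$ ranges over distributions on whose
support $G$ is constant. A single protocol therefore has to be cheap on both
values of $G$. They conjectured a positive answer to the following question.
Equivalently, they conjectured that secure two-party computation is impossible
in this honest-but-curious model.

\begin{question}
Is there a two-party function $G$ with $\QICZ(G)>0$?
\end{question}

The model is demanding in two ways. First, the parties are not trusted to
measure or erase anything: the protocol is unitary, and each party keeps all of
its workspace. Second, the cost is a \emph{sum} over all messages, and it counts
information that is forgotten as well as information that is learned. Spreading
a fixed amount of leakage over many rounds is thus of no use. On the other
hand, the inputs are classical and the parties do follow the protocol.

\subsection{Previous work}

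\paragraph{Classical privacy.}
Chor and Kushilevitz \cite{CK91} showed that the only total Boolean functions
that two classical parties can compute privately are XORs of two local bits.
The obstruction is robust. Every bounded-error classical protocol for $\AND$
reveals $\Omega(1)$ bits on some distribution over its $0$-inputs, however many
rounds it uses \cite{BJKS04}. Klauck \cite{Kla02} showed that quantum
communication does not enlarge the class of functions computable with
\emph{zero} privacy loss.

\paragraph{Impossibility against stronger adversaries.}
Secure quantum evaluation of general functions is impossible when the parties
may cheat \cite{Lo97,Col07,BCS12}. Non-trivial primitives also leak when the
parties may hold their inputs and randomness in superposition \cite{SSS09}.
These results do not decide the Main Question, in which the inputs are fixed
classical strings.

\paragraph{Protocols that are cheap on one value.}
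Klauck \cite{Kla02} found that a small privacy loss can make more functions
computable quantumly. For $\AND$, there is an $r$-message protocol of cost
$O(\log r/r)$ on the $0$-inputs (see \cite{JRS03,BGK18}), which works in the
manner of interaction-free measurement \cite{KWH95}. Braverman, Garg, Ko, Mao,
and Touchette \cite{BGK18} proved a nearly matching lower bound. Since $\AND$
has only one $1$-input, it follows that $\QICZ(\AND)=0$. The technique treats
the two values differently, however. It keeps the informative branch of the
computation small on one value and lets that branch grow on the other.
It does not give privacy when both preimages of $G$ are complicated.

\paragraph{Protocols that protect one party.}
There are quantum private information retrieval protocols in which
entanglement hides the user's index from an honest server with a classical
database \cite{LeG12,KLLR16,ABC19}. Their aim is to hide the index with little
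communication, rather than to hide the rest of the database.

\paragraph{The connection to lifting.}
Anshu, Ben-David, and Kundu \cite{ABK21} came to $\QICZ$ through
query-to-communication lifting. They showed that their conjecture would lift a
simplified form of the positive-weight adversary bound to quantum communication
complexity, with a gadget of constant size. To our knowledge the conjecture has
remained open.

\subsection{Our results}

We write Boolean values as $\pm1$, and we let $\cX$ and $\cY$ be the finite
input sets of Alice and Bob. Functions may be partial unless we call them total.
Our first result answers the Main Question in the negative.

\begin{theorem}\label{thm:main}
Let $G$ be a Boolean function on $\cX\times\cY$, let $N=|\cY|$, and let $k$ be a
positive integer. There is a protocol $\Pi$ with $4Nk+1$ one-qubit messages and
no prior entanglement in which both parties learn $G(x,y)$ with certainty, and
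\[
\QIC(\Pi,\mu)\le\frac{N}{3k}\log(18k^2)
\]
for every distribution $\mu$ on which $G$ is constant.
In particular, $\QICZ(G)=0$ for every $G$.
\end{theorem}

The information cost splits into a part $\IC_A$ for Alice's information about
$y$ and a part $\IC_B$ for Bob's information about $x$
(Lemma~\ref{lem:split}). This lets us give the two parties different outputs
and protect each output from the other party.

\begin{corollary}\label{cor:outputs}
Let $G_A$ and $G_B$ be any functions on $\cX\times\cY$, and let $\epsilon>0$.
There is a zero-error protocol $\Pi$ in which Alice learns $G_A(x,y)$ and Bob
learns $G_B(x,y)$, such that $\IC_A(\Pi,\mu)\le\epsilon$ whenever $G_A$ is
constant on $\mu$, and $\IC_B(\Pi,\mu)\le\epsilon$ whenever $G_B$ is constant
on $\mu$.
\end{corollary}

Taking $G_A$ to be constant and $G_B(x,y)=x_y$ gives oblivious transfer.

Theorem~\ref{thm:main} uses a number of messages exponential in the length of
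Bob's input. Our second result replaces $|\cY|$ by the \emph{nuclear norm}
$\nu(G)$. This is the least total weight with which $G$ can be written as a
combination of rank-one sign matrices (Definition~\ref{def:nu}). By
Grothendieck's inequality, it is within a constant factor of the factorization
norm $\gamma_2(G)$ \cite{LS09}.

\begin{theorem}\label{thm:nuclear}
Let $G$ be a Boolean function, let $\nu=\nu(G)$, and let $m\ge\nu$ be an
integer. There is a protocol $\Pi$ with $2m+1$ messages, each of at most
$\lceil\log|\Dom(G)|\rceil+2$ qubits, and no prior entanglement. It aborts with
probability at most $\nu^2/m$, and otherwise gives $G(x,y)$ to both parties. For
every distribution $\mu$ on which $G$ is constant,
\[
\QIC(\Pi,\mu)\le\frac{2\nu^2}{m}\log\big(e\,m^2|\cX|\big).
\]
\end{theorem}

On $n$-bit strings, equality has $\nu\le3$ and greater-than has $\nu\le2n+1$.
Hence the millionaires' problem can be solved with cost and abort probability at
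most $\epsilon$, using $O(n^2(n+\log(1/\epsilon))/\epsilon)$ messages of $O(n)$
qubits each.

So far, any randomness in the protocol is held coherently by the parties.
Suppose instead that they have private coins which are classical, in the same
sense as their inputs. Then we get efficient protocols for all circuits. The
measure $\IC_T$ below extends $\IC_A$ and $\IC_B$ to a coalition $T$
(Definition~\ref{def:coalition}).

\begin{theorem}\label{thm:circuits}
Let $f$ be a Boolean function of the inputs of $n$ parties, computed by a
circuit of size $s$, and let $k$ be a positive integer. If the parties have
classical private coins, then there is a zero-error protocol $\Pi$ for $f$ with
$O(n^2sk)$ one-qubit messages such that
\[
\IC_T(\Pi,\mu)=O\!\left(\frac{n^2s\log(2k)}{k}\right)
\]
for every coalition $T$ and every distribution $\mu$ on which $f$ is constant.
\end{theorem}

Finally, let $\QICZ_r(G)$ be defined like $\QICZ(G)$, but with protocols limited
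to $r$ messages. Theorem~\ref{thm:main} and the lower bound of \cite{BGK18}
together determine how fast the leakage can vanish.

\begin{corollary}\label{cor:rate}
Let $G$ be a total Boolean function. If $G(x,y)=a(x)b(y)$ for some
$\pm1$-valued $a$ and $b$, then $\QICZ_2(G)=0$. Otherwise, for all
$r\ge4|\cY|+1$,
\[
\Omega\!\left(\frac{1}{r\log^8r}\right)\le\QICZ_r(G)\le
O\!\left(\frac{|\cY|^2\log r}{r}\right).
\]
\end{corollary}

\subsection{Our techniques}

\subsubsection{Main idea for disproving the conjecture}

Suppose that Bob holds an EPR pair and lends one half of it to Alice. She
rotates it by a small angle $\pm\eta$, with the sign given by one of her bits,
and hands it back. Bob learns only about $\eta^2\log(1/\eta)$ bits about the
sign. Yet the rotations add up linearly, so $O(1/\eta)$ of them reveal the sign
with certainty. A classical hint of bias $\eta$ would have to be repeated about
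$1/\eta^2$ times, and there would be no gain. The gap between these two rates is
also what drives the known protocol for $\AND$.

Our task is to let Bob choose \emph{which} sign accumulates without telling
Alice. Alice goes through all the values $G(x,1),\dots,G(x,N)$ and performs each
rotation twice. If Bob does not want the $j$-th value, he flips the travelling
qubit between its two visits, and the second rotation cancels the first. This is
the spin echo, which underlies dynamical decoupling \cite{Hah50,VKL99}. Alice
cannot see the flip, because all she ever holds is half of a maximally entangled
pair. On Bob's side, an unwanted value affects the state only briefly, and only
by the angle $\eta$.

The part of Bob's state that changes by a large amount thus depends only on $y$
and $G(x,y)$, and it costs nothing when $G$ is fixed. What remains is
$O(N/\eta)$ messages of cost $O(\eta^2\log(1/\eta))$ each, and this total tends
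to zero with $\eta$. The argument treats the two values of $G$ identically.

\subsubsection{Main idea for using fewer rounds}

Write $G$ as $\nu$ times an average of products $a_\ell(x)b_\ell(y)$. Alice
rotates by $\eta a_\ell(x)$, and Bob uses his flip to multiply the angle by
$b_\ell(y)$. If $\ell$ is chosen in superposition and Bob then projects back onto
that superposition, the net rotation is by about $\eta G(x,y)/\nu$. This
combines the Zeno effect \cite{MS77} with the term-sampling idea from
Hamiltonian simulation \cite{Cam19}. Now $O(\nu/\eta)$ steps suffice.

Some care is needed when the projection fails. A failed branch that stayed
coherent with the rest of the state could be charged for again in every later
round. We have Bob report the outcome to Alice. The report is free, since the
probability of failure is the same on all inputs.

\subsubsection{Main idea for circuits}

The protocol of Goldreich, Micali, and Wigderson \cite{GMW87} reduces any circuit
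to oblivious transfers of constant size, and we implement these by the echo
protocol. What accumulates in each transfer is now a value masked by a classical
coin. Such values are independent of the real inputs, so again only the small
fluctuations are charged.

\section{Preliminaries and definitions}

\subsection{Entropy}

All logarithms have base $2$. We write $H$ for von Neumann entropy, with
$H(P|W)=H(PW)-H(W)$ and $I(P;Q|W)=H(Q|W)-H(Q|PW)$. We use the following standard
facts; see \cite{Wil17}. Conditional mutual information is non-negative and obeys
the chain rule. Conditioning on a classical register averages over its values.
If the state of $CPQ$ is pure, then $H(C|P)=-H(C|Q)$. If $X$ and $Y$ are
classical, then
\begin{equation}\label{eq:holevo}
I(X;C|YB)\le I(X;CB|Y)\le H(CB|Y).
\end{equation}

\begin{claim}[Entropy of a nearly fixed state]\label{clm:entropy}
Let $\ket v$ be a unit vector, and let $L$ be a subspace orthogonal to it of
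dimension at most $d$, where $d\ge1$. Let $\rho$ be a state supported on the span
of $\ket v$ and $L$, with $\bra v\rho\ket v\ge1-\delta$ for some
$\delta\in(0,1]$. Then $H(\rho)\le\delta\log(ed/\delta)$.
\end{claim}

\begin{proof}
Let $p=1-\bra v\rho\ket v$. Dephasing between $\ket v$ and $L$ cannot decrease
entropy, so $H(\rho)\le h(p)+p\log d$, where $h$ is the binary entropy function.
This is at most $p\log(ed/p)$, which is increasing in $p$ on $(0,1]$.
\end{proof}

\subsection{Protocols and information cost}

Alice and Bob hold their inputs in registers $X$ and $Y$, which they use only as
controls. They take turns applying isometries and sending registers. They may
start from a shared pure state, although our protocols do not need one. We write
$C_t$ for the $t$-th message. We write $A_t$ and $B_t$ for the registers other
than $X$ and $Y$ that Alice and Bob hold while $C_t$ is in transit. For fixed
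inputs, the state of $A_tB_tC_t$ is pure. At the end, each party measures an
output register. Bounded error means error at most $1/3$ on every input in the
domain.

We say that $G$ is \emph{constant on $\mu$} if $\mu$ is supported on $G^{-1}(z)$
for a single value $z$.

\begin{definition}[Quantum information cost \cite{Tou15}]
Run $\Pi$ on the state $\sum_{x,y}\sqrt{\mu(x,y)}\,\ket x_X\ket y_Y\ket{x,y}_R$,
where $R$ is a reference register that neither party holds. Then
\[
\QIC(\Pi,\mu)=\sum_{t:\ \text{Alice sends}}I(R;C_t|YB_t)
+\sum_{t:\ \text{Bob sends}}I(R;C_t|XA_t).
\]
\end{definition}

Some authors include a factor of $1/2$, which makes no difference here.
Once $R$ is traced out, $X$ and $Y$ are classical with distribution $\mu$. On
that state, define
\[
\IC_A(\Pi,\mu)=\sum_t I(Y;C_t|XA_t),\qquad
\IC_B(\Pi,\mu)=\sum_t I(X;C_t|YB_t),
\]
where both sums run over all messages. In $\IC_B$, a message to Bob is charged
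for what he learns, and a message from Bob is charged for what he forgets. The
next identity is due to Lauri\`ere and Touchette \cite{LT17}. We include its
short proof.

\begin{lemma}\label{lem:split}
$\QIC(\Pi,\mu)=\IC_A(\Pi,\mu)+\IC_B(\Pi,\mu)$.
\end{lemma}

\begin{proof}
Consider a message from Alice, and drop the subscript $t$. The state of $RXYABC$
is pure, so
\[
I(R;C|YB)=H(C|YB)-H(C|RYB)=H(C|YB)+H(C|XA).
\]
The right-hand side does not involve $R$, so we may evaluate it with $X$ and $Y$
classical. For each fixed input the state of $ABC$ is pure, which gives
$H(C|XYB)+H(C|XYA)=0$. Subtracting this from the display leaves
$I(X;C|YB)+I(Y;C|XA)$. Messages from Bob are symmetric.
\end{proof}

\subsection{Rotated EPR pairs}

Let $\sigma_X$ and $\sigma_Z$ be the Pauli matrices. For real $\theta$, define
\[
\ket{\Phi_\theta}=\frac{e^{i\theta}\ket{00}+e^{-i\theta}\ket{11}}{\sqrt2}.
\]
A one-qubit operator applied to this state always acts on the first qubit. The
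following properties are immediate.

\begin{claim}\label{clm:epr}
For all real $\theta$ and $\alpha$:
\begin{enumerate}
\item $e^{i\alpha\sigma_Z}\ket{\Phi_\theta}=\ket{\Phi_{\theta+\alpha}}$ and
$e^{i\alpha\sigma_Z}\sigma_X\ket{\Phi_\theta}=\sigma_X\ket{\Phi_{\theta-\alpha}}$.
\item $\ket{\Phi_{\theta+\alpha}}=\cos\alpha\,\ket{\Phi_\theta}
+\sin\alpha\,\ket{\Phi_{\theta+\pi/2}}$, and the two states on the right are
orthogonal. In particular, $\ket{\Phi_{\pi/4}}$ and $\ket{\Phi_{-\pi/4}}$ are
orthogonal.
\item In both $\ket{\Phi_\theta}$ and $\sigma_X\ket{\Phi_\theta}$, each qubit on
its own is maximally mixed.
\end{enumerate}
\end{claim}

\section{Counterexample to the impossibility of secure computation}
\label{sec:echo}

\subsection{The echo protocol}

Identify $\cY$ with $\{1,\dots,N\}$. If $G$ is partial, extend it arbitrarily to
a total function. The protocol is given in Algorithm~\ref{alg:echo}. In it, a
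\emph{visit for $j$} consists of two messages: Bob sends the qubit $C$ to Alice,
and she applies $e^{i\eta G(x,j)\sigma_Z}$ to it and sends it back. The order of
the visits is fixed, so Alice knows $j$ from the round number. She keeps no
workspace.

\begin{algorithm}[ht]
\caption{$\Echo(G,k)$}\label{alg:echo}
$\eta\gets\pi/(8k)$\;
Bob prepares $\ket{\Phi_0}$ on two qubits $CB$\;
\For{$i=1,\dots,k$}{
  \For{$j=1,\dots,N$}{
    Make a visit for $j$\;
    \lIf{$j\ne y$}{Bob applies $\sigma_X$ to $C$}
    Make a visit for $j$\;
    \lIf{$j\ne y$}{Bob applies $\sigma_X$ to $C$}
  }
}
Bob applies a unitary taking $\ket{\Phi_{\pi/4}}$ and $\ket{\Phi_{-\pi/4}}$ to
basis states that encode $+1$ and $-1$\;
\end{algorithm}

We call one pass through the inner loop a \emph{step}. There are $Nk$ steps, with
four messages each.

\begin{lemma}\label{lem:states}
Fix an input $(x,y)$ and let $z=G(x,y)$. Consider a step with index $j$, and let
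$w=G(x,j)$. Let $\theta=2\eta zc$, where $c$ is the number of earlier steps with
index $y$. The state of $CB$ during the four messages of this step is as follows.
\[
\begin{array}{c|cccc}
 & \text{first} & \text{second} & \text{third} & \text{fourth}\\ \hline
j=y & \ket{\Phi_\theta} & \ket{\Phi_{\theta+\eta z}}
    & \ket{\Phi_{\theta+\eta z}} & \ket{\Phi_{\theta+2\eta z}}\\
j\ne y & \ket{\Phi_\theta} & \ket{\Phi_{\theta+\eta w}}
    & \sigma_X\ket{\Phi_{\theta+\eta w}} & \sigma_X\ket{\Phi_\theta}
\end{array}
\]
After the last step the state is $\ket{\Phi_{z\pi/4}}$, so Bob obtains $z$ with
certainty.
\end{lemma}

\begin{proof}
If a step begins in the state $\ket{\Phi_\theta}$, then the table follows from
part~1 of Claim~\ref{clm:epr}. The step then ends in
$\ket{\Phi_{\theta+2\eta z}}$ if $j=y$, and in $\ket{\Phi_\theta}$ otherwise.
Induction on the steps gives the stated value of $\theta$. There are $k$ steps
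with index $y$, and $2\eta k=\pi/4$.
\end{proof}

\subsection{The information cost}

\begin{lemma}\label{lem:echo-cost}
For every distribution $\mu$, we have $\IC_A(\Echo(G,k),\mu)=0$. If $G$ is
constant on $\mu$, then
\[
\IC_B(\Echo(G,k),\mu)\le\sum_tH(C_tB_t|Y)\le\frac{N}{3k}\log(18k^2).
\]
\end{lemma}

\begin{proof}
The register $A_t$ is empty. By Lemma~\ref{lem:states} and part~3 of
Claim~\ref{clm:epr}, the message $C_t$ is maximally mixed on every input.
Hence $I(Y;C_t|XA_t)=0$ for all $t$.

Now let $G$ have the constant value $z$ on $\mu$. The first inequality is
\eqref{eq:holevo}. For the second, condition on $Y=y$. The angle $\theta$ in
Lemma~\ref{lem:states} is then fixed for each step. Every state in the table is
therefore a fixed pure state, of entropy $0$, apart from the two that involve
$w$.

Those two occur only in the $(N-1)k$ steps with $j\ne y$. Up to a fixed unitary,
each of them is a mixture of $\ket{\Phi_{\theta+\eta}}$ and
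$\ket{\Phi_{\theta-\eta}}$. By part~2 of Claim~\ref{clm:epr}, any such mixture is
supported on the span of $\ket{\Phi_\theta}$ and $\ket{\Phi_{\theta+\pi/2}}$, and
it has weight $\cos^2\eta\ge1-\eta^2$ on $\ket{\Phi_\theta}$.
Claim~\ref{clm:entropy} with $d=1$ bounds its entropy by $\eta^2\log(e/\eta^2)$.
Summing over the messages gives at most
\[
2Nk\cdot\eta^2\log\frac{e}{\eta^2}
=\frac{\pi^2N}{32k}\log\frac{64ek^2}{\pi^2}
\le\frac{N}{3k}\log(18k^2).
\]
This bound holds for each $y$, so it also holds on average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run $\Echo(G,k)$, and then have Bob send Alice a copy of the result. This takes
$4Nk+1$ one-qubit messages, and it never errs by Lemma~\ref{lem:states}. If $G$ is
constant on $\mu$, then the last message is in a fixed pure state and costs
nothing. The bound follows from Lemmas~\ref{lem:split} and~\ref{lem:echo-cost}.
Letting $k\to\infty$ gives $\QICZ(G)=0$.
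\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:outputs}]
Encode the values of $G_A$ and $G_B$ in binary. Run $\Echo$ once for each bit of
$G_B$. Then run it once for each bit of $G_A$, with the roles of the parties
exchanged. A finished run leaves behind only a basis state, which is held by the
party receiving that bit and is determined by that party's output.

Suppose that $G_B$ is constant on $\mu$. Then the registers that Bob keeps from
finished runs are in a fixed pure state, and we may ignore them. By
Lemma~\ref{lem:echo-cost}, each run for a bit of $G_B$ adds $O(|\cY|\log(2k)/k)$
to $\IC_B$, and each run for a bit of $G_A$ adds $0$. The argument for $\IC_A$ is
symmetric. Take $k$ large enough.
\end{proof}

\section{Fewer rounds from the nuclear norm}

\subsection{A single step}

\begin{definition}[Nuclear norm]\label{def:nu}
For a Boolean function $G$, let $\nu(G)$ be the minimum of
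$\sum_\ell\lambda_\ell$ over all representations
\[
G(x,y)=\sum_{\ell=1}^K\lambda_\ell\,a_\ell(x)b_\ell(y)
\qquad\text{for all }(x,y)\in\Dom(G),
\]
where $\lambda_\ell>0$, $a_\ell\colon\cX\to\{\pm1\}$, and
$b_\ell\colon\cY\to\{\pm1\}$.
\end{definition}

This is a linear program with $|\Dom(G)|$ equality constraints, so it has an
optimal solution with $K\le|\Dom(G)|$. Fix such a solution, and let
$\nu=\nu(G)\ge1$ and $p_\ell=\lambda_\ell/\nu$. Given $m\ge\nu$, set
\[
\varphi=\frac{\pi}{4m},\qquad
\eta=\arctan(\nu\tan\varphi),\qquad
\delta=(1-\nu^{-2})\sin^2\eta.
\]
Convexity of the tangent on $[0,\pi/4]$ gives $\tan\varphi\le1/m$. Hence
$\eta\le\nu/m$ and $\delta\le\nu^2/m^2\le1$.

Bob uses two $K$-dimensional registers $J,J'$ and two qubits $S,S'$. Let
$\ket\omega=\sum_\ell\sqrt{p_\ell}\,\ket{\ell,\ell}_{JJ'}$. Bob's unitary $V_y$
reads $\ell$ from $J'$ and applies $\sigma_X$ to $S$ if $b_\ell(y)=-1$. Alice's
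unitary $U_x$ reads $\ell$ from $J$ and applies $e^{i\eta a_\ell(x)\sigma_Z}$
to $S$.

\begin{lemma}\label{lem:step}
Let $(x,y)\in\Dom(G)$ and $z=G(x,y)$. For every $\theta$,
\[
V_yU_xV_y\,\ket\omega\ket{\Phi_\theta}
=\sqrt{1-\delta}\,\ket\omega\ket{\Phi_{\theta+z\varphi}}+\sqrt\delta\,\ket\xi,
\]
where $\ket\xi$ is a vector of norm at most $1$ that is annihilated by
$\ket\omega\bra\omega\otimes I$. Moreover, just before and just after $U_x$ is
applied, the reduced state of $JS$ is
\[
\tau=\sum_\ell p_\ell\ket\ell\bra\ell\otimes\frac I2 .
\]
\end{lemma}

\begin{proof}
Let $d_\ell=a_\ell(x)b_\ell(y)$, so that $\sum_\ell p_\ell d_\ell=z/\nu$. By
part~1 of Claim~\ref{clm:epr}, the left-hand side equals
$\sum_\ell\sqrt{p_\ell}\,\ket{\ell,\ell}\ket{\Phi_{\theta+\eta d_\ell}}$.
Applying $\bra\omega$ and using part~2 of the claim gives
\[
\sum_\ell p_\ell\ket{\Phi_{\theta+\eta d_\ell}}
=\cos\eta\,\ket{\Phi_\theta}+\frac z\nu\sin\eta\,\ket{\Phi_{\theta+\pi/2}}
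=\frac{\cos\eta}{\cos\varphi}\,\ket{\Phi_{\theta+z\varphi}},
\]
where the last equality uses $\tan\eta=\nu\tan\varphi$. The squared norm of this
vector is $\cos^2\eta+\nu^{-2}\sin^2\eta=1-\delta$, which proves the first
statement. For the second, tracing out $J'$ makes $J$ classical with distribution
$(p_\ell)$. For each $\ell$, the qubit $S$ is maximally mixed by part~3 of the
claim.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:nuclear}]
Bob starts with $\ket\omega\ket{\Phi_0}$, and the parties repeat the following
$m$ times. Bob applies $V_y$ and sends $JS$. Alice applies $U_x$ and returns
$JS$. Bob applies $V_y$ again and tests whether $JJ'$ is in the state
$\ket\omega$.

The test is performed unitarily. Bob writes its outcome into two fresh qubits,
keeps one, and sends the other, the \emph{report}, with his next message. Alice
keeps every report. If a test fails, the protocol aborts: Bob keeps the contents
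of $JS$ and sends zeros in their place along with the report, and all later
messages consist of zeros. If all $m$ tests pass, then by Lemma~\ref{lem:step}
the state of $SS'$ is $\ket{\Phi_{z\pi/4}}$. Bob reads off $z$ and sends it with
the last report.

There are $2m+1$ messages, each of at most $\lceil\log K\rceil+2$ qubits. Given
that the earlier tests passed, a test fails with probability exactly $\delta$,
whatever the input. So the protocol aborts with probability at most
$m\delta\le\nu^2/m$.

Now let $G$ have the constant value $z$ on $\mu$, and fix a message $t$. Let $F$
be the list of reports delivered \emph{before} this message. Both $A_t$ and $B_t$
contain a copy of $F$. Hence $F$ is classical in the reduced state of $XYA_tC_t$,
and also in that of $XYB_tC_t$. Its distribution does not depend on the input.
Each of the terms $I(Y;C_t|XA_t)$ and $I(X;C_t|YB_t)$ is therefore an average,
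over the values of $F$, of the same term for the conditioned state, in which the
inputs still have distribution $\mu$.

If $F$ contains a failure, then $C_t$ is in a fixed pure state and both terms
vanish. So condition on $F$ containing only passes.

Consider Alice's term. Her workspace holds only $F$. If the message is the first
one or is sent by Alice, then its state is $\tau$. Any other message is a
mixture. With probability $\delta$ it consists of a failure report and zeros.
With probability $1-\delta$ it consists of a pass report together with $\tau$, or
together with $z$ in the last message. None of these states depends on the input
drawn from $\mu$, so Alice's term is $0$.

Consider Bob's term, and condition further on $Y=y$. During the first message,
the state of $C_tB_t$ does not depend on $x$, so the term is $0$. Each of the
other $2m$ messages is either Alice's reply in some iteration $i$ or the message
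from Bob that follows this reply. In both cases, the state of $C_tB_t$ is the
image, under an isometry that does not depend on $x$, of
\[
\sqrt{1-\delta}\,\ket\omega\ket{\Phi_{iz\varphi}}+\sqrt\delta\,\ket{\xi_x}.
\]
The first vector does not depend on $x$. The vectors $\ket{\xi_x}$ are orthogonal
to it and span a space of dimension at most $|\cX|$. By \eqref{eq:holevo} and
Claim~\ref{clm:entropy}, the term is at most
$(\nu^2/m^2)\log(e|\cX|m^2/\nu^2)$. Summing over the $2m$ messages, and using
$\nu\ge1$ and Lemma~\ref{lem:split}, proves the theorem.
\end{proof}

It remains to justify the two examples from the introduction. The indicator
$[x=y]$ is the average of $(-1)^{u\cdot x}(-1)^{u\cdot y}$ over all strings $u$,
so the $\pm1$ version of equality has $\nu\le3$. Next,
\[
[x>y]=\sum_{i=1}^n[x_{<i}=y_{<i}]\;x_i(1-y_i).
\]
Each summand is an average of products $a(x)b(y)$ with $a$ and $b$ valued in
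$[-1,1]$, and so it is a convex combination of rank-one sign matrices. Hence the
$\pm1$ version of greater-than has $\nu\le2n+1$.

\section{Circuits and many parties}

In this section there are $n$ parties, and each pair is joined by a quantum
channel. Party $i$ has an input $X_i$ and a string of uniformly random coins,
independent of all inputs and of the other coins. The coins are treated like the
inputs. They are used only as controls, and all information quantities are
computed with the inputs and coins classical.

\begin{definition}[Information cost of a coalition]\label{def:coalition}
Let $T$ be a set of parties, with complement $\bar T$. Let $W$ consist of the
inputs and coins of $T$, and let $M_t$ consist of the other registers that $T$
holds while $C_t$ is in transit. Define
\[
\IC_T(\Pi,\mu)=\sum_tI(X_{\bar T};C_t|WM_t),
\]
where the sum is over all messages between $T$ and $\bar T$, in either direction.
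\end{definition}

For two parties without coins, this recovers $\IC_A$ and $\IC_B$. In a
\emph{$1$-out-of-$4$ oblivious transfer}, a sender has four bits and a receiver
has an index. The receiver obtains the indexed bit, and the sender obtains
nothing. We use the following classical result.

\begin{theorem}[{\cite{GMW87}; see \cite[Section~7.5]{Gol04}}]\label{thm:gmw}
Let $f$ be a Boolean function of the inputs of $n$ parties, computed by a circuit
of size $s$ (counting input gates). There is a zero-error classical protocol for
$f$ that sends $O(n^2s)$ bits over private channels and makes $O(n^2s)$ calls to
an ideal $1$-out-of-$4$ oblivious transfer, in a fixed order, with the following
property. For each coalition $T$, let its view consist of its inputs, its coins,
and all the messages and transfer outputs that it receives. The distribution of
this view depends only on $x_T$ and $f(x)$.
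\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
Run the protocol of Theorem~\ref{thm:gmw}, sending its classical bits as basis
states. Carry out the transfers one at a time. Implement each one by
$\Echo(G,k)$ with $G(x,y)=x_y$ and $N=4$, with the receiver playing Bob. By
Lemma~\ref{lem:states} the transfers never err, and there are $O(n^2sk)$ messages
in all. For fixed inputs and coins, every register is in a basis state, except
for the two qubits of the transfer in progress.

Fix $T$, and let $f$ be constant on $\mu$. Let $V$ be the complete view of $T$ in
the classical protocol on the same inputs and coins. It includes $W$, and
Theorem~\ref{thm:gmw} gives $I(X_{\bar T};V|X_T)=0$. By the chain rule,
$I(X_{\bar T};V|W)=0$ as well. For each message between $T$ and $\bar T$, we thus
have
\[
I(X_{\bar T};C_t|WM_t)\le I(X_{\bar T};C_tM_tV|W)=I(X_{\bar T};C_tM_t|V).
\]
The view $V$ determines all the basis-state registers held by $T$. There are
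three cases.

If $C_t$ is a classical bit, then $V$ determines it too, and the right-hand side
is $0$.

If $C_t$ belongs to a transfer whose sender is in $T$, then the other qubit of the
pair is outside $T$. So $C_t$ is maximally mixed for all inputs and coins, and the
right-hand side is again $0$.

If $C_t$ belongs to a transfer whose receiver is in $T$, then $V$ determines the
index and the output of that transfer. The right-hand side is at most
$H(C_tM_t|V)$. Given $V$, the only uncertainty is in the two qubits of the
transfer, and Lemma~\ref{lem:echo-cost} applies to them. It bounds the sum of
these entropies over the whole transfer by $(4/(3k))\log(18k^2)$.

Summing over the $O(n^2s)$ transfers completes the proof.
\end{proof}

\section{The optimal rate}

\subsection{The proof}

We use the following lower bound of Braverman, Garg, Ko, Mao, and Touchette.

\begin{theorem}[\cite{BGK18}]\label{thm:and}
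Let $r\ge2$, and let $\Pi$ be a protocol with at most $r$ messages that computes
the $\AND$ of two bits with error at most $1/3$ on all four inputs. Prior
entanglement is allowed. Then $\QIC(\Pi,\mu)=\Omega(1/(r\log^8r))$ for some
distribution $\mu$ supported on $\{00,01,10\}$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
If $G(x,y)=a(x)b(y)$, then Alice sends $a(x)$ and Bob replies with $G(x,y)$. When
$G$ is constant on $\mu$, each of these messages is a basis state that is
determined by $x$ alone and also by $y$ alone. Both therefore cost nothing.

Otherwise, the sign matrix of $G$ has rank at least $2$, so it has a nonsingular
$2\times2$ submatrix. Such a submatrix has exactly three equal entries. After
relabeling the inputs and the output, it is the matrix of $\AND$, with the three
equal entries as its $0$-inputs. A protocol for $G$ restricts to a protocol for
this submatrix, and $G$ is constant on every distribution over those three
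entries. The lower bound now follows from Theorem~\ref{thm:and}. The upper bound
is Theorem~\ref{thm:main} with $k=\lfloor(r-1)/(4|\cY|)\rfloor$.
\end{proof}

\subsection{Further discussion}

Our protocols are not cheap on distributions where the value of $G$ is uncertain.
In the echo protocol, the accumulated phase then carries information about the
output. Bob forgets this information whenever he sends the qubit, and he relearns
it whenever the qubit returns. So there is no conflict with lower bounds on the
unconditioned information cost. Theorem~\ref{thm:main} shows that all but a
vanishing amount of this traffic can be about the output itself.

One consequence is a barrier for lower bounds. Applying Theorem~\ref{thm:main} to
a composed function $f\circ G^n$ gives a protocol whose cost is arbitrarily small
on every distribution that fixes the $n$ values of the gadget. An argument that
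lower bounds the information cost only on such distributions must therefore lose
a factor that grows with the number of rounds. This closes the route to lifting
proposed in \cite{ABK21}. It is not evidence against the lifting statements
themselves.

We make no claim of security against parties who deviate from the protocol, and
none is possible in general \cite{Lo97,BCS12}. In the echo protocol, Alice could
find $y$ by measuring the travelling qubit on each visit. Bob could learn every
$G(x,j)$ by using a separate pair for each $j$.

We leave two questions open. First, we have not shown that the factor $\nu(G)^2$
in Theorem~\ref{thm:nuclear} is necessary. In particular, we do not know whether,
without classical coins, the inner product function needs exponentially many
rounds to reach a small constant leakage. Second, we do not know whether
Theorem~\ref{thm:circuits} can be made to work without classical coins for three
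or more parties, even if efficiency is ignored.

\begin{thebibliography}{KWH{\etalchar{+}}95}
\providecommand{\etalchar}[1]{$^{#1}$}
\small

\bibitem[ABC$^+$19]{ABC19}
D.~Aharonov, Z.~Brakerski, K.-M.~Chung, A.~Green, C.-Y.~Lai, and O.~Sattath.
On quantum advantage in information theoretic single-server PIR.
\emph{EUROCRYPT}, 2019.

\bibitem[ABK21]{ABK21}
A.~Anshu, S.~Ben-David, and S.~Kundu.
On query-to-communication lifting for adversary bounds.
\emph{Computational Complexity Conference}, 2021.

\bibitem[BCS12]{BCS12}
H.~Buhrman, M.~Christandl, and C.~Schaffner.
Complete insecurity of quantum protocols for classical two-party computation.
\emph{Physical Review Letters}, 2012.

\bibitem[BGK$^+$18]{BGK18}
M.~Braverman, A.~Garg, Y.~K.~Ko, J.~Mao, and D.~Touchette.
Near-optimal bounds on the bounded-round quantum communication complexity of
disjointness. \emph{SIAM Journal on Computing}, 2018.

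\bibitem[BJKS04]{BJKS04}
Z.~Bar-Yossef, T.~S.~Jayram, R.~Kumar, and D.~Sivakumar.
An information statistics approach to data stream and communication complexity.
\emph{Journal of Computer and System Sciences}, 2004.

\bibitem[Cam19]{Cam19}
E.~Campbell. Random compiler for fast Hamiltonian simulation.
\emph{Physical Review Letters}, 2019.

\bibitem[CK91]{CK91}
B.~Chor and E.~Kushilevitz. A zero-one law for Boolean privacy.
\emph{SIAM Journal on Discrete Mathematics}, 1991.

\bibitem[Col07]{Col07}
R.~Colbeck. Impossibility of secure two-party classical computation.
\emph{Physical Review A}, 2007.

\bibitem[GMW87]{GMW87}
O.~Goldreich, S.~Micali, and A.~Wigderson. How to play any mental game.
\emph{STOC}, 1987.

\bibitem[Gol04]{Gol04}
O.~Goldreich. \emph{Foundations of Cryptography, Volume 2: Basic Applications}.
Cambridge University Press, 2004.

\bibitem[Hah50]{Hah50}
E.~L.~Hahn. Spin echoes. \emph{Physical Review}, 1950.

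\bibitem[JRS03]{JRS03}
R.~Jain, J.~Radhakrishnan, and P.~Sen.
A lower bound for the bounded round quantum communication complexity of set
disjointness. \emph{FOCS}, 2003.

\bibitem[Kla02]{Kla02}
H.~Klauck. On quantum and approximate privacy. \emph{STACS}, 2002.

\bibitem[KLLR16]{KLLR16}
I.~Kerenidis, M.~Lauri\`ere, F.~Le~Gall, and M.~Rennela.
Information cost of quantum communication protocols.
\emph{Quantum Information and Computation}, 2016.

\bibitem[KWH$^+$95]{KWH95}
P.~Kwiat, H.~Weinfurter, T.~Herzog, A.~Zeilinger, and M.~A.~Kasevich.
Interaction-free measurement. \emph{Physical Review Letters}, 1995.

\bibitem[LeG12]{LeG12}
F.~Le~Gall. Quantum private information retrieval with sublinear communication
complexity. \emph{Theory of Computing}, 2012.

\bibitem[Lo97]{Lo97}
H.-K.~Lo. Insecurity of quantum secure computations.
\emph{Physical Review A}, 1997.

\bibitem[LS09]{LS09}
N.~Linial and A.~Shraibman.
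Lower bounds in communication complexity based on factorization norms.
\emph{Random Structures and Algorithms}, 2009.

\bibitem[LT17]{LT17}
M.~Lauri\`ere and D.~Touchette.
The flow of information in interactive quantum protocols: the cost of
forgetting. \emph{ITCS}, 2017.

\bibitem[MS77]{MS77}
B.~Misra and E.~C.~G.~Sudarshan. The Zeno's paradox in quantum theory.
\emph{Journal of Mathematical Physics}, 1977.

\bibitem[SSS09]{SSS09}
L.~Salvail, C.~Schaffner, and M.~Sot\'akov\'a.
On the power of two-party quantum cryptography. \emph{ASIACRYPT}, 2009.

\bibitem[Tou15]{Tou15}
D.~Touchette. Quantum information complexity. \emph{STOC}, 2015.

\bibitem[VKL99]{VKL99}
L.~Viola, E.~Knill, and S.~Lloyd. Dynamical decoupling of open quantum systems.
\emph{Physical Review Letters}, 1999.

\bibitem[Wil17]{Wil17}
M.~M.~Wilde. \emph{Quantum Information Theory}, second edition.
Cambridge University Press, 2017.

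\end{thebibliography}

\end{document}
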